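\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
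\newcommand{\les}{\lesssim}

\title{\bf Weak solutions of the Einstein vacuum equations\\ which are not determined by their past}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every smooth Lorentzian metric in dimension four is a weak $H^1_{\rm loc}$ limit of weak solutions of the Einstein vacuum equations in the Geroch--Traschen class. In this class there are curved solutions which agree with Minkowski space outside a compact subset of spacetime, so geometric uniqueness fails, and there are solutions on $\R^4$ with negative mass. The proof is a convex integration scheme with two intermittent building blocks: thin plane gravitational waves, and thin tubes in which the light cones rotate.
\end{abstract}

\section{Introduction}
This paper concerns the Einstein vacuum equations
\begin{equation}\label{eq:EVE}
\Ric(g)_{\mu\nu}=\partial_\alpha\Gamma^\alpha_{\mu\nu}-\partial_\nu\Gamma^\alpha_{\alpha\mu}
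+\Gamma^\alpha_{\alpha\beta}\Gamma^\beta_{\mu\nu}-\Gamma^\alpha_{\nu\beta}\Gamma^\beta_{\alpha\mu}=0
\end{equation}
on a smooth four-dimensional manifold $\MM$. The unknown $g$ is a metric of signature $(-,+,+,+)$, and $\Gamma$ denotes its Christoffel symbols. The simplest solution is the Minkowski metric $\eta$ on $\R^4$, where we use coordinates $(t,x^1,x^2,x^3)$.

\subsection{Rigidity of smooth solutions}
Smooth solutions of \eqref{eq:EVE} are determined by their past, up to isometry, in the domain of dependence~\cite{CB52,CBG}. For instance, a smooth solution which equals $\eta$ for $t\le 0$ is flat near $\{t=0\}$. This property is called {\em geometric uniqueness}. A second form of rigidity is the {\em positivity of mass}~\cite{SY,Wit}: the exterior of a Schwarzschild solution of negative mass cannot be filled in with complete smooth vacuum initial data.

\subsection{Weak solutions and threshold regularity}
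The expression in \eqref{eq:EVE} is a distribution as soon as $\Gamma\in L^2_{\rm loc}$. This leads to the standard class of weak solutions, introduced by Geroch--Traschen~\cite{GT}; see also LeFloch--Mardare~\cite{LM}.

\begin{definition}[\bf Weak solution]\label{def:weak}
A measurable Lorentzian metric $g$ on $\MM$ is a weak solution of \eqref{eq:EVE} if, in every smooth chart, $g,g^{-1}\in L^\infty_{\rm loc}$, $\partial g\in L^2_{\rm loc}$, and \eqref{eq:EVE} holds in the sense of distributions.
\end{definition}

For the incompressible Euler equations, weak solutions may have compact support in spacetime~\cite{Sch,Shn}. De Lellis--Sz\'ekelyhidi~\cite{DLS09,DLS13} identified this as an instance of the flexibility discovered by Nash~\cite{Nash}. Klainerman~\cite{Kla} has asked where the threshold between rigidity and flexibility lies for supercritical Hamiltonian evolution equations in general.

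For \eqref{eq:EVE}, the existing work is on the rigid side. The local theory has been brought down to $H^{2+}$ metrics~\cite{KR,ST} and to $L^2$ curvature~\cite{KRS}. Luk--Rodnianski~\cite{LR17} prove existence and uniqueness for metrics whose Christoffel symbols are only square integrable, provided that they have additional regularity in the angular directions of a double null foliation. Convex integration has recently been applied to some nonlinear wave equations~\cite{MQ,QZ}, but these results do not cover \eqref{eq:EVE}. To our knowledge, it has been open whether the Einstein vacuum equations have a flexible side at all, and in particular {\em whether geometric uniqueness holds for the solutions of Definition~\ref{def:weak}}.

\subsection{Burnett's conjecture}\label{sec:Burnett}
The obstacle to convex integration is that gravitational waves carry positive energy. Suppose that smooth vacuum metrics converge uniformly, with bounded derivatives, to a metric $g_0$. Burnett~\cite{Bur} conjectured that $g_0$ solves the massless Einstein--Vlasov system. Under hypotheses of this kind, Green--Wald~\cite{GW} showed that $\Ric(g_0)$ is traceless and satisfies the weak energy condition. The conjecture has been proved under gauge or symmetry assumptions~\cite{LR20,GTdC,HL24}, and limits with $\Ric(g_0)\neq0$ are constructed in~\cite{HL18,LR20,Tou}.

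Thus small oscillations can change the averaged Ricci tensor only within a proper cone. An iteration scheme, on the other hand, must correct errors of every sign.

\subsection{Results and new ideas}
We prove that for weak solutions there is no restriction on the limit.

\begin{theorem}[\bf Main result]\label{thm:main}
Let $(\MM,g_0)$ be any smooth four-dimensional Lorentzian manifold. There exist weak solutions $g^{(n)}$ of \eqref{eq:EVE} on $\MM$, $n\geq1$, such that:
\begin{enumerate}
\item[(i)] $g^{(n)}=g_0$ almost everywhere on the set $\{\Ric(g_0)=0\}$;
\item[(ii)] $g^{(n)}$ and $(g^{(n)})^{-1}$ are bounded in $L^\infty_{\rm loc}$ uniformly in $n$, and $g^{(n)}\rightharpoonup g_0$ weakly in $H^1_{\rm loc}$.
\end{enumerate}
\end{theorem}

For example, de Sitter space is a weak limit of weak vacuum solutions. Property (i) allows us to glue vacuum regions together, which gives the following.

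\begin{corollary}\label{cor:main}
On $\R^4$ there exist weak solutions of \eqref{eq:EVE} of each of the following kinds:
\begin{enumerate}
\item[(a)] $g=\eta$ outside the unit ball, and $g$ is smooth with nonzero Riemann tensor on a smaller ball;
\item[(b)] $g=\eta$ for $t\le0$, and $g$ is smooth with nonzero Riemann tensor on a sequence of time slabs accumulating at $\{t=0\}$;
\item[(c)] $g$ is a Schwarzschild metric of any prescribed negative mass in the region $\R\times\{|x|>1\}$.
\end{enumerate}
\end{corollary}

Since the curvature in (a) and (b) is nonzero on open sets where $g$ is smooth, this non-uniqueness is not an effect of the choice of coordinates. We stress the scope of the result. Our construction gives bounded metrics, not continuous ones, and it turns the light cones over on sets of small measure. It says nothing about solutions which are required to be globally hyperbolic, or to be continuous as in Christodoulou's formulation of strong cosmic censorship~\cite{Chr}.

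The starting point is the idea used by Beekie--Buckmaster--Vicol~\cite{BBV} for ideal MHD, which builds on~\cite{BV}. There, a conservation law obstructs spatially homogeneous building blocks. These are replaced by {\em intermittent} ones, which oscillate in a single direction $k$ and are polarized along two directions orthogonal to $k$. The self-interaction of such a block has size one, while the unwanted interactions are small in $L^1$. A plane gravitational wave has the same geometry. When it is made intermittent, the error in the transport equation for its amplitude is small in $L^1$. We may therefore add $-k\otimes k$ to the Ricci tensor, for any null covector $k$ and with an {\em arbitrary} amplitude. Two further ideas are needed.

First, we need the opposite sign. The space of Lorentzian metrics of fixed determinant on a plane contains closed geodesics, along which the light cone rotates, and these have negative energy. We run through such a geodesic $m$ times as we approach a timelike plane in $\R^4$. The metric stays bounded, the effect on the Ricci tensor has size $m^2$, and the error has size $m$. This is affordable in $H^1$ because a set of codimension two has zero capacity. The resulting {\em intermittent tubes} are modelled on cylindrical vacuum solutions of Levi-Civita type, including those with complex exponents, which go back to Lewis and van Stockum~\cite{Lew,vS}. Their radii follow the critical scaling of Cioranescu--Murat~\cite{CM}.

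Second, the perturbations are not small in $L^\infty$, so the metric might degenerate during the iteration. We prevent this by using the tubes also to {\em move} the error. A tube concentrates the error in its core, and a change of coordinates near the core makes the metric there better conditioned. Rotations are used only after the metric has been returned to a fixed compact set.

Deforming the Ricci tensor by many small local modifications is also the principle behind Lohkamp's construction of Riemannian metrics with $\Ric<0$~\cite{Loh}.

\section{Outline of the paper}
Let $\Sym$ be the space of symmetric $4\times4$ matrices and $\LL\subset\Sym$ the open set of those with Lorentzian signature. Norms $|\cdot|$ and integrals are Euclidean. We measure the degeneracy of a metric by
\[
N(g)=|g|^2+|g^{-1}|^2 .
\]
The sublevel sets of $N$ are compact subsets of $\LL$. We have $N\ge8$, and $\nabla N(g)=2(g-g^{-3})$ vanishes only where $N(g)=8$.

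We construct smooth metrics $g_q$ whose {\em Ricci errors} $\Ric(g_q)$ tend to zero in $L^1$, by repeated use of the following statement.

\begin{proposition}[\bf Main Iteration]\label{prop:iteration}
There is a universal constant $\Lambda\geq 9$, and for every compact $\KK\subset\LL$ a constant $C_\KK$, with the following property. Let $\Omega\subset\R^4$ be bounded and open, $g:\Omega\to\KK$ smooth, $E\in L^1(\Omega;\Sym)$ and $\tau>0$. Then there is a smooth $\tilde g:\Omega\to\LL$ with $\tilde g-g\in C_c^\infty(\Omega)$ and
\begin{align*}
\norm{\Ric(\tilde g)-\Ric(g)+E}_{L^1}&\le\tfrac12\norm{E}_{L^1},
&\norm{\partial(\tilde g-g)}_{L^2}^2&\le C_\KK\norm{E}_{L^1},\\
\norm{\tilde g-g}_{L^1}&\le\tau,
&N(\tilde g)&\le\max\{N(g),\Lambda\}+\tau\quad\text{in }\Omega .
\end{align*}
\end{proposition}

Section~\ref{sec:local} reduces the proposition to the vanishing of a function $\RR$ on $\LL\times\Sym$. Section~\ref{sec:algebra} contains the linear algebra, and Section~\ref{sec:blocks} the building blocks. In Section~\ref{sec:error} we show that $\RR=0$. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:final}.

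\section{Localization}\label{sec:local}
Let $\Lambda\ge9$ be a parameter, to be fixed in Section~\ref{sec:vanish}. The next definition measures how accurately a constant tensor can be added to the Ricci curvature.

\begin{definition}[\bf Residual]\label{def:res}
Let $g^*\in\LL$, $A\in\Sym$ and $\delta>0$. The pair $(g^*,A)$ is $\delta$-attainable if there are an open neighborhood $\UU\subset\LL$ of $g^*$ and a constant $C$ such that the following holds. For every bounded open $O\subset\R^4$, every smooth $g:O\to\UU$ and all $\kappa,\tau>0$, there is a smooth $\tilde g:O\to\LL$ with $\tilde g-g\in C^\infty_c(O)$ and
\begin{subequations}\label{eq:att}
\begin{align}
\norm{\Ric(\tilde g)-\Ric(g)-\kappa A}_{L^1(O)}&\le\delta\kappa|O|,\label{eq:att:a}\\
\norm{\partial(\tilde g-g)}_{L^2(O)}^2&\le C\kappa|O|,\label{eq:att:b}\\
\norm{\tilde g-g}_{L^1(O)}&\le\tau,\label{eq:att:c}\\
N(\tilde g)&\le\max\{N(g),\Lambda\}+\tau\quad\text{in }O.\label{eq:att:d}
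\end{align}
\end{subequations}
The residual $\RR(g^*,A)$ is the infimum of all such $\delta$.
\end{definition}

The set $\UU$ and the constant $C$ may depend on $\delta$. They may not depend on $O,\kappa,\tau$, or on the derivatives of $g$.

\begin{lemma}\label{lem:sub}
We have $\RR(g^*,A)\le|A|$, and $\RR(g^*,\cdot)$ is positively homogeneous and subadditive.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
The first claim follows by taking $\tilde g=g$, and the second by rescaling $\kappa$. Suppose that $(g^*,A_i)$ is $\delta_i$-attainable with $\UU_i,C_i$, for $i=1,2$, and let $g:O\to\UU_1\cap\UU_2$. Apply the definition for $A_1$, with a small $\tau'\le\tau/2$, to obtain $g'$. The set $O'=\{g'\in\UU_2\}$ is open. As $\tau'\to0$ we have $g'\to g$ in measure, so $|O\setminus O'|\to0$. Now apply the definition for $A_2$ to $g'$ on $O'$, with $\tau/2$. The result satisfies \eqref{eq:att} for $A_1+A_2$, with $C=2C_1+2C_2$ and $\delta=\delta_1+\delta_2+|A_2||O\setminus O'|/|O|$.
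\end{proof}

\begin{remark}\label{rem:cubes}
To bound $\RR$ it suffices to verify \eqref{eq:att} on all sufficiently small cubes around each point of $O$, with edges parallel to a fixed orthonormal frame. Indeed, given $\sigma>0$, Vitali's theorem provides finitely many disjoint such cubes which fill $O$ up to measure $\sigma|O|$. Adding the perturbations gives \eqref{eq:att} on $O$ with $\delta+\sigma|A|$. We may thus assume that $O$ is a small cube and that $g$ is smooth, with values in $\UU$, near $\overline O$.
\end{remark}

Our perturbations depend on a slow variable $x$ and a fast variable $Y$. The next lemma bounds all terms in the Ricci tensor which contain a slow derivative. Intermittency will make them small in $L^1$.

\begin{lemma}[\bf Freezing]\label{lem:freeze}
Let $\hat g(x)=g(x)+D(x,Y(x))$, with $g,D,Y$ smooth. Assume that $g$ and $\hat g$ take values in a compact set $\KK\subset\LL$ and that $|\partial_xD|\le C_0$. Let $\Ric^{\rm fr}(x)$ be the Ricci tensor at $x'=x$ of the frozen metric
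\[
x'\mapsto g(x)+D\big(x,\,Y(x)+dY(x)(x'-x)\big).
\]
Then, with a constant depending only on $\KK$, $C_0$, $\norm{g}_{C^2}$ and $\norm{dY}_{C^1}$,
\[
|\Ric(\hat g)-\Ric(g)-\Ric^{\rm fr}|\les|D|+|\partial_xD|+|\partial_x^2D|+|\partial_YD|+|\partial_x\partial_YD| .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:freeze}]
Write $\Ric(g)=\mathcal A(g)[\partial^2g]+\mathcal B(g)[\partial g,\partial g]$, where $\mathcal A,\mathcal B$ are smooth on $\LL$, and expand $\Ric(\hat g)$ by the chain rule. The term containing $\partial_Y^2D$ and the term quadratic in $\partial_YD$ add up to $\Ric^{\rm fr}$. The terms with no derivative of $D$ give $\Ric(g)+O(|D|)$. Each remaining term is a bounded coefficient times one of $\partial_xD$, $\partial_x^2D$, $\partial_YD$, $\partial_x\partial_YD$.
\end{proof}

\section{Linear Algebra}\label{sec:algebra}
Let $V\subset\R^4$ be a two-dimensional subspace. Choose Euclidean orthonormal coordinates $x=(z,Y)\in\R^2\times\R^2$ with $V=\{Y=0\}$; such a change of coordinates preserves $N$ and all our norms. If $S$ is a symmetric $2\times2$ matrix and $\xi$ is an $\R^2$-valued one-form, we write $S[\xi]=S_{ij}\,\xi^i\otimes\xi^j$. By completing the square, every $g\in\LL$ for which $V$ is timelike can be written uniquely as
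\begin{equation}\label{eq:split}
g=\gamma[dz+a\,dY]+|b\,dY|^2 .
\end{equation}
Here $\gamma=g|_V$ is Lorentzian, $a\in\R^{2\times2}$, and $b$ is symmetric and positive definite. The triple $(\gamma,a,b)$ is a smooth chart on this open subset of $\LL$.

A {\em datum} is a quadruple $(V,S,\dot a,\dot b)$, where $S,\dot a,\dot b$ are $2\times2$ matrices and $S,\dot b$ are symmetric. Given a datum and a metric \eqref{eq:split}, let $K$ be the traceless part of $\gamma^{-1}S$, and define the path
\[
g_s=\gamma_s[dz+a_s\,dY]+|b_s\,dY|^2,\qquad \gamma_s=\gamma e^{sK},\quad a_s=a+s\dot a,\quad b_s=b+s\dot b .
\]
The matrix $\gamma_s$ is symmetric with $\det\gamma_s=\det\gamma<0$, so $g_s\in\LL$ as long as $b_s>0$. We also set
\begin{equation}\label{eq:TQP}
T_s=(\gamma_sK)[dz+a_s\,dY],\qquad P=|b\,dY|^2,\qquad Q=\tfrac14\tr(K^2).
\end{equation}
The tensor $T_s$ is traceless with respect to $g_s$, while $\tr_gP=2$. Multiplying $(S,\dot a,\dot b)$ by a number $\chi$ replaces $g_s,T_s,Q$ by $g_{\chi s},\chi T_{\chi s},\chi^2Q$.

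The datum is {\em admissible at $g$} if $V$ is timelike for $g$, if $b_s>0$ on $[0,1]$, and if
\[
\text{either}\quad N(g_s)<\Lambda\ \text{ for all }s\in[0,1],\qquad\text{or}\quad\tfrac{d}{ds}N(g_s)<0\ \text{ for all }s\in[0,1].
\]
This is an open condition on $g$, and it implies $N(g_s)\le\max\{N(g),\Lambda\}$ on $[0,1]$. The datum is a {\em rotation at $g$} if $\dot a=\dot b=0$, $K^2=-\Id$, and $N(g_s)<\Lambda$ for all $s\in\R$.

The two lemmas below are proved in Appendix~\ref{app:geom}.

\begin{lemma}[\bf First Geometric Lemma]\label{lem:geom1}
For every $\delta>0$ there is $\Lambda\ge9$ such that the following holds. If $N(g)\le9$, $\tr_gA=0$ and $|A|\le1$, then
\[
A=\sum_ic_iP_i-\sum_jk_j\otimes k_j+A',\qquad |A'|\le\delta .
\]
Here the sums are finite, $c_i\ge0$, each $P_i$ is the tensor $P$ of a rotation at $g$, and each $k_j$ is a null covector for $g$.
\end{lemma}

\begin{lemma}[\bf Second Geometric Lemma]\label{lem:geom2}
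For every $g^*\in\LL$ there are a compact neighborhood $\mathcal N$ of $g^*$, a number $N^*<\max\{N(g^*),9\}$, a constant $C$ and finitely many data, all independent of $\Lambda\geq9$, such that for every $g\in\mathcal N$:
\begin{enumerate}
\item[(i)] each datum is admissible at $g$, and its endpoint satisfies $N(g_1)\le N^*$;
\item[(ii)] every $A\in\Sym$ is a linear combination of the tensors $-T_0-QP$ of these data, with coefficients in $[0,C|A|]$.
\end{enumerate}
\end{lemma}

\section{Constructing the Perturbation: Intermittent waves and tubes}\label{sec:blocks}

\subsection{Intermittent gravitational waves}
We combine the high frequency ansatz of Choquet-Bruhat~\cite{CB69} with the concentrated profiles of~\cite{BBV}.

\begin{lemma}\label{lem:wave}
If $k$ is a null covector for $g^*$, then $\RR(g^*,-k\otimes k)=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:wave}]
Let $k\ne0$, and fix a small $\sigma>0$. Every metric near $g^*$ has the form $L^\top g^*L$ with $L$ near $\Id$. Hence, if $\UU$ is small, each metric in $\UU$ has a null covector $k'\neq 0$ with $|k'\otimes k'-k\otimes k|<\sigma$, and two orthonormal covectors orthogonal to $k'$. All three have Euclidean norm less than a constant $C_1=C_1(g^*,k)$.

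Let $g$ be a smooth metric with values in $\UU$. By the method of characteristics, near any point there is a smooth solution of the eikonal equation $g^{-1}(d\varphi,d\varphi)=0$ with $d\varphi=k'$ at that point. By Remark~\ref{rem:cubes} we may therefore assume that near $\overline O$ we have such a function, with $d\varphi\neq0$ and $|d\varphi\otimes d\varphi-k\otimes k|<\sigma$. We may also assume that we have smooth orthonormal one-forms $e^1,e^2$ orthogonal to $d\varphi$, and that $|d\varphi|,|e^i|\le C_1$. Take $\chi\in C_c^\infty(O;[0,1])$ equal to $1$ outside a set of measure $\sigma|O|$, and put $\alpha=\kappa^{1/2}\chi$.

Fix $\psi\in C_c^\infty(0,1)$ with $\int(\psi')^2=2$. For $\theta\in(0,1)$ let $\Psi$ be the $1$-periodic function equal to $\theta^{1/2}\psi(\cdot/\theta)$ on $[0,1]$. Then
\[
\int_0^1(\Psi')^2=2,\qquad\int_0^1|\Psi'|\les\theta^{1/2}.
\]
The function $\Psi\Psi''+\frac12(\Psi')^2+1$ has mean zero, so it equals $\Theta''$ for a periodic $\Theta$. With $e_\pm=e^1\otimes e^1\pm e^2\otimes e^2$, define
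\[
\tilde g=g+\lambda^{-1}\alpha\,\Psi(\lambda\varphi)\,e_-+\lambda^{-2}\alpha^2\,\Theta(\lambda\varphi)\,e_+ .
\]
We apply Lemma~\ref{lem:freeze} with $Y=\varphi$. In suitable linear coordinates the frozen metric is a plane wave $-2\,dY dv+h_{ij}(Y)\,dy^idy^j$. Its Ricci tensor is $dY\otimes dY$ multiplied by
\[
-\tfrac12\tr(h^{-1}h'')+\tfrac14\tr\big((h^{-1}h')^2\big)
=\alpha^2\big(-\Theta''+\Psi\Psi''+\tfrac12(\Psi')^2\big)+O_\theta(\lambda^{-1})
=-\alpha^2+O_\theta(\lambda^{-1}).
\]
For large $\lambda$ it follows that
\[
|\Ric(\tilde g)-\Ric(g)+\alpha^2d\varphi\otimes d\varphi|\le C'|\Psi'(\lambda\varphi)|+O_\theta(\lambda^{-1}),
\]
where $C'$ is independent of $\theta$ and $\lambda$. Moreover,
\[
|\partial(\tilde g-g)|\le2C_1^3\kappa^{1/2}|\Psi'(\lambda\varphi)|+O_\theta(\lambda^{-1}).
\]
Since $d\varphi\ne0$, we have $\int_OF(\lambda\varphi)\,dx\to|O|\int_0^1F$ for every continuous $1$-periodic $F$. We choose first $\theta$ small and then $\lambda$ large. This gives \eqref{eq:att:a} with $\delta=(2+|k|^2)\sigma$, and \eqref{eq:att:b} with $C=9C_1^6$. The bounds \eqref{eq:att:c} and \eqref{eq:att:d} hold because $\tilde g\to g$ uniformly. Since $\sigma$ is arbitrary, the lemma follows.
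\end{proof}

\subsection{Intermittent tubes}
Let $\omega\ge0$ be smooth and supported in $[c,1-c]$ for some $c>0$, with $\int_0^12r\,\omega(r)\,dr=1$. Put $W(r)=\int_0^r2r'\omega(r')\,dr'$. For $R>0$ and small $\eps>0$ define
\[
\varrho=Re^{-1/\eps},\qquad p(r)=W(r/\varrho)-W(r/R),\qquad u(r)=\eps\int_r^\infty p(r')\,\frac{dr'}{r'} .
\]
We have $0\le p\le1$. The function $p$ equals $1$ on $[\varrho,cR]$ and vanishes outside $[c\varrho,(1-c)R]$. Frullani's integral gives $u(0)=\eps\log(R/\varrho)=1$. Consequently
\begin{equation}\label{eq:u}
0\le u\le\eps\log^+\frac Rr,\qquad0\le1-u\le\eps\log^+\frac r{c\varrho},\qquad|r^ju^{(j)}|\les_j\eps\quad(j\ge1).
\end{equation}
As a radial function on $\R^2$, $u$ satisfies
\begin{equation}\label{eq:Lapu}
\tfrac12\Delta u=\eps R^{-2}\omega(r/R)-\eps\varrho^{-2}\omega(r/\varrho).
\end{equation}

A tube is a metric which is independent of $z$ and follows the path $g_s$ as $|Y|$ decreases from $R$ to $\varrho$. It will be nearly Ricci flat except at these two scales. We include a parameter $\chi$, which will serve as a cutoff.

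\begin{lemma}[\bf A single tube]\label{lem:tube}
Fix $\omega$ and a datum. Let $\UU$ be open with compact closure in $\LL$, and assume that the datum is admissible at every point of $\overline\UU$. For $R>0$ and small $\eps>0$ there is a smooth map $G=G(g,\chi,Y)$ from $\UU\times[0,1]\times\R^2$ to $\LL$ with the following properties, where $s=u(|bY|)$.
\begin{enumerate}
\item[(i)] $G=g$ if $\chi=0$ or $|bY|\ge(1-c)R$, and $\partial_YG$ is supported where $\varrho\les|Y|\les R$.
\item[(ii)] $|G-g_{\chi s}|\les\eps$.
\item[(iii)] For $0\le i\le2$ we have $|\partial_{g,\chi}^i(G-g)|\les s+\eps$ and $|\partial^i_{g,\chi}\partial_YG|\les\eps/|Y|$.
\item[(iv)] For fixed $(g,\chi)$, the metric $G$ on $\R^2_z\times\R^2_Y$ satisfies
\[
\Ric(G)=-\frac{\eps}{R^2}\,\omega\Big(\frac{|bY|}R\Big)\big(\chi T_0+\chi^2QP\big)
+\frac{\eps}{\varrho^2}\,\omega\Big(\frac{|b_\chi Y|}\varrho\Big)\chi T_\chi+\mathcal E,
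\qquad\int_{\R^2}|\mathcal E|\,dY\les\eps^2 .
\]
\end{enumerate}
The implicit constants depend only on $\omega$, $\UU$ and the datum.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
We write the formulas for $\chi=1$. In general we apply them to the datum multiplied by $\chi$, and all bounds are uniform in $\chi$.

\smallskip\noindent{\em Step 1: the model metric.} Let $(r,\vartheta)$ be polar coordinates for $X\in\R^2$. Set
\[
\ell=-\tfrac12Q\eps u,\qquad\zeta=Q\eps\big(1-u-W(r/R)\big),\qquad h=\frac{dr^2}{1-\zeta}+r^2d\vartheta^2,
\]
and
\[
G_0=(e^\ell\gamma e^{uK})[dz]+h .
\]
The function $\zeta$ vanishes for $r\le c\varrho$ and for $r\ge(1-c)R$. In particular $G_0$ is smooth.

For a metric $\Upsilon(X)[dz]+h$, with $h$ a metric in the $X$ variables, put $J=\Upsilon^{-1}d\Upsilon$ and $f=\frac12\log|\det\Upsilon|$. The mixed components of the Ricci tensor vanish, and
\[
\Ric_{zz}=-\tfrac12\Upsilon\big(\operatorname{div}_hJ+\langle df,J\rangle_h\big),\qquad
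\Ric_{XX}=\Ric(h)-\nabla^2_hf-\tfrac14\tr(J\otimes J).
\]
These standard identities (see e.g.~\cite{Lott}) hold in any signature. In our case $df=d\ell$ and $J=d\ell\,\Id+du\,K$, and the Gauss curvature of $h$ is $\zeta'/(2r)$. Thus
\begin{align}
\Ric_{zz}&=-\tfrac12e^\ell\gamma e^{uK}\Big((\Delta_h\ell+|d\ell|_h^2)\,\Id+(\Delta_hu+\langle d\ell,du\rangle_h)K\Big),\label{eq:Rzz}\\
\Ric_{XX}&=\frac{\zeta'}{2r}\,h-\nabla_h^2\ell-\tfrac12d\ell\otimes d\ell-Q\,du\otimes du .\label{eq:RXX}
\end{align}
We measure errors with the weight
\[
w(r)=r^{-2}\big(\one_{[c\varrho,\varrho]}+\one_{[cR,R]}+\eps\one_{[c\varrho,R]}\big),\qquad\int_0^\infty w(r)\,r\,dr\les1 .
\]
We have $|\Delta u|\les\eps w$, $|u'|=\eps p/r$, $|\ell'|\les\eps^2p/r$, $|\zeta|+r|\zeta'|\les\eps$, and
\begin{equation}\label{eq:zeta}
\frac{\zeta'}{2r}=\frac{Q\eps^2p}{2r^2}-\frac{Q\eps}{R^2}\,\omega(r/R)=O(\eps w).
\end{equation}
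Hence $\Delta_hu=(1-\zeta)\Delta u-\frac12\zeta'u'=\Delta u+O(\eps^2w)$. The terms $\Delta_h\ell$, $|d\ell|^2_h$ and $\langle d\ell,du\rangle_h$ are $O(\eps^2w)$. The Christoffel symbols of $h$ in the coordinates $X$ are $O(\eps/r)$, so $\nabla^2_h\ell$ differs from the Euclidean Hessian $\nabla^2\ell$ by $O(\eps^2w)$. Finally,
\begin{equation}\label{eq:cancel}
-\nabla^2\ell-Q\,du\otimes du=-\frac{Q\eps^2p}{2r^2}\,|dX|^2+Q\Big(\frac\eps2\Delta u+\frac{\eps^2(p-p^2)}{r^2}\Big)dr^2 .
\end{equation}
The last term in \eqref{eq:cancel} is $O(\eps^2w)$, and the first cancels against the first term in \eqref{eq:zeta}. By \eqref{eq:u} we have $u=O(\eps)$ for $r\ge cR$, and $u=1-O(\eps)$ for $r\le\varrho$. Inserting these facts and \eqref{eq:Lapu} into \eqref{eq:Rzz}--\eqref{eq:RXX} gives
\begin{equation}\label{eq:model}
\Ric(G_0)=-\frac\eps{R^2}\,\omega(r/R)\big((\gamma K)[dz]+Q|dX|^2\big)+\frac\eps{\varrho^2}\,\omega(r/\varrho)\,(\gamma_1K)[dz]+O(\eps^2w).
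\end{equation}

\smallskip\noindent{\em Step 2: the change of coordinates.} With $s=u(|bY|)$, define
\[
\Phi(z,Y)=(z+a_sY,\ X),\qquad X=b_sY,\qquad G=\Phi^*G_0 .
\]
The tensor $G$ is independent of $z$, and $|X|\sim|Y|$. Property (i) follows from the definitions.

Let $\mathcal D$ denote any of the operators $\partial_g$, $\partial_\chi$, $Y^i\partial_{Y^j}$. We write $F=\OO(\eps)$ if $|\mathcal D^nF|\les_n\eps$ for all $n\ge0$. By \eqref{eq:u} we have $\mathcal Ds=\OO(\eps)$, and so $|\mathcal D^nX|\les_n|Y|$. Using \eqref{eq:u} again, together with $|X|\sim|Y|$, we find that
\[
u(|X|)-s,\qquad\ell(|X|),\qquad\zeta(|X|),\qquad d\Phi-\begin{pmatrix}\Id&a_s\\0&b_s\end{pmatrix}
\]
are all $\OO(\eps)$. Since $h=|dX|^2+\frac{\zeta}{1-\zeta}\,dr^2$, this shows that $G=g_s+\OO(\eps)$. The path $g_s$ is smooth in $s$ and in the parameters, and it equals $g$ at $s=0$. This proves (ii) and (iii).

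For small $\eps$ the map $\Phi$ is a local diffeomorphism, so $\Ric(G)=\Phi^*\Ric(G_0)$. The first term of \eqref{eq:model} is supported where $|Y|\sim R$. There $s=O(\eps)$, so replacing $(a_s,b_s)$ by $(a,b)$ costs $O(\eps^2R^{-2})$. The second term is supported where $|Y|\sim\varrho$. There $s=1-O(\eps)$, so replacing $(a_s,b_s)$ by $(a_1,b_1)$ costs $O(\eps^2\varrho^{-2})$. Lastly, $\int w(|X|)\,dY\les1$ because $|X|\sim|Y|$. Recalling \eqref{eq:TQP}, we obtain (iv).
\end{proof}

\section{The Ricci Error}\label{sec:error}

\subsection{The error of an array of tubes}
We fill a cube with parallel tubes. The first term in Lemma~\ref{lem:tube}(iv) then becomes almost constant. The second is supported in the cores, where the metric is close to $g_1$, and we correct it there.

\begin{lemma}\label{lem:array}
If a datum is admissible at $g\in\LL$, then
\begin{equation}\label{eq:array}
\RR(g,-T_0-QP)\le\frac{\det b}{\det b_1}\,\RR(g_1,-T_1).
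\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:array}]
Denote the given point by $g^*$, and mark the associated objects with a star. Put $A^*=T_0^*+Q^*P^*$ and $\mu=\det b^*/\det b_1^*$. Suppose that $(g_1^*,-T_1^*)$ is $\delta_1$-attainable, with neighborhood $\UU_1$ and constant $C_1$. Fix $\sigma\in(0,1)$.

\smallskip\noindent{\em Choice of $\omega$ and $\UU$.} Choose $\omega$ such that $\omega(|\cdot|)$ is within $\sigma\pi$ of the indicator of the unit disc in $L^1(\R^2)$. Then choose a neighborhood $\UU$ of $g^*$ as in Lemma~\ref{lem:tube}, so small that for every metric in $\overline\UU$:
\begin{itemize}
\item $g_1\in\UU_1$, $|T_0+QP-A^*|\le\sigma$ and $|T_1-T_1^*|\le\sigma$;
\item $|bY|\ge(1-c)|b^*Y|$ for all $Y$;
\item the $L^1$ distance from $\omega(|b\,\cdot|)$ to the indicator of $\{|b^*Y|<1\}$ is at most $2\sigma$ times the area of this ellipse, and likewise for $b_1$ and $b_1^*$.
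\end{itemize}

\smallskip\noindent{\em The array.} By Remark~\ref{rem:cubes}, let $O=O_z\times O_Y$ be a cube, let $g$ be smooth near $\overline O$ with values in $\UU$, and let $\kappa,\tau>0$. Take $\chi\in C_c^\infty(O_z;[0,1])$ equal to $1$ on an open set $O_z'$ with $|O_z'|\ge(1-\sigma)|O_z|$. For a small $R_0>0$, Vitali's theorem gives finitely many disjoint ellipses
\[
E_j=\{|b^*(Y-Y_j)|<R_j\}\Subset O_Y,\qquad R_j\le R_0,\qquad\sum_j|E_j|\ge(1-\sigma)|O_Y| .
\]
Let $G_j$ be the tube with $R=R_j$ and $\eps=\eps_j:=\kappa R_j^2$, and let $\varrho_j$ be its inner radius. Note that
\begin{equation}\label{eq:sumeps}
\sum_j\eps_j\le\pi^{-1}\det(b^*)\,\kappa|O_Y| .
\end{equation}
Define $\hat g(x)=G_j(g(x),\chi(z),Y-Y_j)$ on $O_z\times E_j$, and $\hat g=g$ elsewhere. By Lemma~\ref{lem:tube}(i), $\hat g-g\in C_c^\infty(O)$. Below, $o(1)$ refers to the limit $R_0\to0$, with $g,\chi,\kappa,\sigma$ fixed.

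By Lemma~\ref{lem:tube}(ii) and admissibility,
\[
N(\hat g)\le\max\{N(g),\Lambda\}+o(1).
\]
By \eqref{eq:u}, for each $z$ we have
\begin{equation}\label{eq:slow}
\int_{E_j}\Big(s+\eps_j+\frac{\eps_j}{|Y-Y_j|}\Big)dY\les\eps_jR_j .
\end{equation}
The sum of these quantities is $o(1)$ by \eqref{eq:sumeps}. Lemma~\ref{lem:tube}(iii) then shows that $\norm{\hat g-g}_{L^1}=o(1)$. Since $s\le1$, it also shows that the derivatives of $\hat g-g$ which fall on $g(x)$ or $\chi(z)$ are $o(1)$ in $L^2$. The remaining derivatives satisfy
\[
\int_{E_j}|\partial_YG_j|^2\,dY\les\eps_j^2\big(1+\log(R_j/\varrho_j)\big)\les\eps_j .
\]
For small $R_0$ we conclude that $\norm{\partial(\hat g-g)}_{L^2}^2\le C_2\kappa|O|$, where $C_2$ depends only on $\omega$, $\UU$ and the datum.

\smallskip\noindent{\em The Ricci tensor.} By Lemma~\ref{lem:freeze}, Lemma~\ref{lem:tube}(iii) and \eqref{eq:slow}, the difference $\Ric(\hat g)-\Ric(g)$ agrees with the frozen Ricci tensor up to $o(1)$ in $L^1(O)$. The latter is given by Lemma~\ref{lem:tube}(iv), and the terms $\mathcal E$ contribute $O(\sum_j\eps_j^2)=o(1)$. Define the cores and their amplitudes by
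\[
O_j=O_z'\times\{|b_1^*(Y-Y_j)|<\varrho_j\},\qquad\kappa_j=\eps_j\varrho_j^{-2}.
\]
For small $R_0$ we have $O_j\subset O_z\times E_j$, and
\begin{equation}\label{eq:mass}
\sum_j\kappa_j|O_j|=\mu\kappa|O_z'|\sum_j|E_j|\le\mu\kappa|O| .
\end{equation}
For $z\in O_z'$ we compare the two main terms in Lemma~\ref{lem:tube}(iv) with $-\kappa A^*\one_{E_j}$ and $\kappa_jT_1^*\one_{O_j}$, using the choice of $\UU$. For $z\notin O_z'$ their $L^1(dY)$ norms are at most a constant times $\kappa|E_j|$, by the normalization of $\omega$. Altogether,
\begin{equation}\label{eq:hatRic}
\Big\|\Ric(\hat g)-\Ric(g)+\kappa A^*-\sum_j\kappa_jT_1^*\one_{O_j}\Big\|_{L^1(O)}\le C_3\sigma\kappa|O|+o(1),
\end{equation}
where $C_3$ depends only on $g^*$ and the datum.

\smallskip\noindent{\em Correction in the cores.} On $O_j$ we have $\chi=1$ and $s=1-O(\eps_j)$. By Lemma~\ref{lem:tube}(ii), $\hat g(O_j)\subset\UU_1$ when $R_0$ is small. We fix such an $R_0$, making also all the terms $o(1)$ as small as needed. On each $O_j$ we apply Definition~\ref{def:res} for $(g_1^*,-T_1^*)$ to $\hat g$, with amplitude $\kappa_j$ and with tolerances whose sum is at most $\tau/2$. By \eqref{eq:mass} and \eqref{eq:hatRic}, the resulting metric satisfies \eqref{eq:att} for $A=-A^*$, with
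\[
\delta=\mu\delta_1+(C_3+1)\sigma,\qquad C=2C_2+2\mu C_1 .
\]
Taking the infimum over $\sigma$ and $\delta_1$ proves \eqref{eq:array}.
\end{proof}

\subsection{Vanishing of the residual}\label{sec:vanish}

\begin{proposition}\label{prop:zero}
There is $\Lambda\ge9$ for which $\RR=0$ on $\LL\times\Sym$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
For $t\geq 8$ let
\[
M(t)=\sup\{\RR(g,A):N(g)\le t,\ |A|\le1\},
\]
and let $M_0(t)$ be the same supremum restricted to $\tr_gA=0$. Both functions are nondecreasing, and $M_0\le M\le1$. Recall that $T_1$ is traceless for $g_1$. By Lemmas~\ref{lem:sub}, \ref{lem:geom2} and~\ref{lem:array}, every $g^*\in\LL$ has a neighborhood on which
\begin{equation}\label{eq:descent}
\RR(g,A)\le C(g^*)\,M_0(N^*)\,|A|,\qquad\text{where }N^*<\max\{N(g^*),9\}.
\end{equation}
Neither the neighborhood nor $C(g^*)$ depends on $\Lambda$. Covering the compact set $\{N\le9\}$, we find a universal constant $C_*$ such that
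\begin{equation}\label{eq:M1}
M(9)\le C_*M_0(9).
\end{equation}
We now fix $\Lambda$ by applying Lemma~\ref{lem:geom1} with $\delta=1/(2C_*)$.

Consider a rotation at $g$. It has $Q=-\frac12$, and $T_s$ is periodic in $s$. The datum multiplied by any $m\geq1$ is admissible, so \eqref{eq:array} and Lemma~\ref{lem:sub} give
\[
\tfrac12m^2\,\RR(g,P)\le\RR\big(g,\tfrac12m^2P-mT_0\big)+m|T_0|\le m|T_m|+m|T_0| .
\]
Letting $m\to\infty$ we obtain $\RR(g,P)=0$. By this and Lemma~\ref{lem:wave}, only the term $A'$ in Lemma~\ref{lem:geom1} contributes to the residual. Hence $M_0(9)\le M(9)/(2C_*)$. Together with \eqref{eq:M1} this gives $M(9)=0$.

Let $t^*=\sup\{t:M(t)=0\}\ge9$, and suppose that $t^*<\infty$. If $N(g^*)\le t^*$, then $N^*<t^*$ in \eqref{eq:descent}, and so $\RR(g,\cdot)=0$ for $g$ near $g^*$. Thus $\RR$ vanishes over an open neighborhood of $\{N\le t^*\}$. Since the sublevel sets of $N$ are compact, this neighborhood contains $\{N\le t\}$ for some $t>t^*$, a contradiction.
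\end{proof}

\subsection{Verification of the inductive estimates}
We can now prove Proposition~\ref{prop:iteration}. Let $\{A_i\}$ be a finite $\frac18$-net in the unit sphere of $\Sym$. By Proposition~\ref{prop:zero}, every pair $(g^*,A_i)$ is $\frac18$-attainable. We may therefore cover $\KK$ by finitely many open sets $\UU$, on each of which Definition~\ref{def:res} holds for all the $A_i$, with $\delta=\frac18$ and a common constant $C$.

We may assume that $E\ne0$. Choose a step function $\sum_jB_j\one_{O_j}$ within $\frac18\norm{E}_{L^1}$ of $-E$ in $L^1$, where the $O_j\Subset\Omega$ are finitely many disjoint open cubes and $B_j\ne0$. After subdividing, each $g(O_j)$ lies in one of the sets $\UU$. Put $\kappa_j=|B_j|$, so that $\sum_j\kappa_j|O_j|\le\frac98\norm{E}_{L^1}$, and choose $A_{i(j)}$ within $\frac18$ of $B_j/\kappa_j$. Apply \eqref{eq:att} on each $O_j$, with tolerances whose sum is at most $\tau$. Then
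\[
\norm{\Ric(\tilde g)-\Ric(g)+E}_{L^1}\le\Big(\frac18+\frac98\cdot\frac14\Big)\norm{E}_{L^1}\le\frac12\norm{E}_{L^1}.
\]
The other three bounds follow from \eqref{eq:att:b}--\eqref{eq:att:d}, with $C_\KK=\frac98C$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}
Take a locally finite cover of $\MM$ by coordinate balls $B_1,B_2,\dots$, each relatively compact in its chart, and set
\[
\Omega_i=\Big(B_i\setminus\bigcup_{j<i}\overline{B_j}\Big)\cap\{\Ric(g_0)\ne0\}.
\]
These sets are open and disjoint, and they cover $\{\Ric(g_0)\neq0\}$ up to a null set. In the chart of $B_i$, let $N_i=\max\{\sup_{B_i}N(g_0),\Lambda\}$ and $\KK_i=\{N\le N_i+1\}$.

Fix $n\ge1$. In this section a subscript $q$ on $g$ denotes the step of the iteration. Given $g_q$, we obtain $g_{q+1}$ by applying Proposition~\ref{prop:iteration} in every $\Omega_i$, with $E=\Ric(g_q)$ and $\tau=2^{-q-1}/n$. Each $g_q$ is smooth on $\MM$, since the perturbations form a locally finite family with compact supports. By induction, in $\Omega_i$ we have $N(g_q)\le N_i+1-2^{-q}$, so that $g_q$ takes values in $\KK_i$, and
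\begin{align*}
\norm{\Ric(g_q)}_{L^1(\Omega_i)}&\le2^{-q}\norm{\Ric(g_0)}_{L^1(\Omega_i)},\\
\norm{\partial(g_{q+1}-g_q)}^2_{L^2(\Omega_i)}&\le2^{-q}C_{\KK_i}\norm{\Ric(g_0)}_{L^1(\Omega_i)},\\
\norm{g_{q+1}-g_q}_{L^1(\Omega_i)}&\le2^{-q-1}/n .
\end{align*}
Outside $\bigcup_i\Omega_i$ we have $g_q=g_0$, and $\Ric(g_q)=0$ almost everywhere.

It follows that $g_q$ converges almost everywhere and in $H^1_{\rm loc}$ to a Lorentzian metric $g^{(n)}$. This metric takes values in $\KK_i$ on $\Omega_i$ and satisfies (i). In any chart, the inverses $g_q^{-1}$ are locally uniformly bounded and converge almost everywhere. Hence $\Gamma(g_q)\to\Gamma(g^{(n)})$ in $L^2_{\rm loc}$, and $\Ric(g_q)\to\Ric(g^{(n)})$ in distributions. Since $\Ric(g_q)\to0$ in $L^1_{\rm loc}$, the metric $g^{(n)}$ is a weak solution.

The local $L^\infty$ and $H^1$ bounds above do not depend on $n$, and $\|g^{(n)}-g_0\|_{L^1(\Omega_i)}\le1/n$. This proves (ii). \qed

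\begin{proof}[Proof of Corollary~\ref{cor:main}]
For any smooth function $\chi$ on $\R^4$, the tensor
\[
g_0=\eta+\chi\,\big((x^1)^2-(x^2)^2\big)\,(dt-dx^3)^2
\]
is Lorentzian, because $dt-dx^3$ is null. On an open set where $\chi$ is a nonzero constant, it is a vacuum plane wave with nonzero Riemann tensor. For (a), take $\chi$ supported in the unit ball and equal to $1$ near the origin. For (b), take $\chi=\chi(t)$ vanishing for $t\le0$ and equal to nonzero constants on a sequence of intervals accumulating at $0$. For (c), take
\[
g_0=-f\,dt^2+f^{-1}dr^2+r^2g_{\mathbb S^2},\qquad r=|x|,\qquad f=1-\frac{2m\,\chi(r)}r,
\]
where $m<0$, and $\chi\ge0$ vanishes near $0$ and equals $1$ for $r\ge1$. In each case the claim follows from Theorem~\ref{thm:main}(i).
\end{proof}

\appendix
\section{Proof of Geometric Lemmas}\label{app:geom}
A quadratic form which vanishes on all null covectors of $g$ is a multiple of $g^{-1}$. By duality, the tensors $k\otimes k$ with $k$ null span the nine-dimensional space of $g$-traceless symmetric tensors. Both proofs use this fact.

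\begin{proof}[Proof of Lemma~\ref{lem:geom1}]
If $N(g)\le9$, diagonalizing $g$ gives a $g$-orthonormal coframe $f^0,\dots,f^3$ which, together with its dual frame, is bounded by a universal constant. Fix unit vectors $v_1,\dots,v_9\in\R^3$ such that the tensors $(1,v_i)\otimes(1,v_i)$ form a basis of the $\eta$-traceless tensors. With $k_i=f^0+\sum_{l=1}^3v_i^lf^l$ we have
\[
A=\sum_i\alpha_i\,k_i\otimes k_i,\qquad|\alpha_i|\les1 .
\]
The terms with $\alpha_i\le0$ already have the required form.

Consider one of the other terms. After rotating $f^1,f^2,f^3$ we may assume that $k_i=k=f^0+f^1$. For $\beta>0$ introduce the boosted coframe
\[
e^0=f^0\cosh\beta+f^1\sinh\beta,\qquad e^1=f^0\sinh\beta+f^1\cosh\beta,\qquad e^2=f^2,\qquad e^3=f^3 .
\]
Let $V=\ker e^1\cap\ker e^2$, let $S$ be the restriction of $e^0\otimes e^3+e^3\otimes e^0$ to $V$, and let $\dot a=\dot b=0$. In the basis of $V$ dual to $e^0,e^3$ we have $K=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so $K^2=-\Id$. Furthermore $P=e^1\otimes e^1+e^2\otimes e^2$ and
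\[
g_s=P+\cos s\,(e^3\otimes e^3-e^0\otimes e^0)+\sin s\,(e^0\otimes e^3+e^3\otimes e^0).
\]
In the boosted coframe $g_s$ is an orthogonal matrix. Hence $N(g_s)$ is bounded for $s\in\R$ by a constant depending only on $\beta$, and the datum is a rotation once $\Lambda$ exceeds this constant. Since $2e^1=\exp(\beta)\,k+\exp(-\beta)(f^1-f^0)$, we have
\[
|k\otimes k-4\exp(-2\beta)P|\les\exp(-2\beta).
\]
We choose $\beta$ in terms of $\delta$, and then $\Lambda$ in terms of $\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:geom2}]
Suppose first that $N(g^*)\ge9$, so that $B=\nabla N(g^*)\ne0$. Call a timelike plane $V$ {\em good} if it does not contain the range of $B$. The variations of $(a,b)$ in \eqref{eq:split} produce exactly the symmetric tensors which vanish on $V\times V$. The matrix $B$ is orthogonal to all of these only if its range lies in $V$. Thus, for a good plane and any $S$, we can choose $(\dot a,\dot b)$ such that $\frac d{ds}N(g^*_s)<0$ at $s=0$. After multiplication by a small positive number, the datum satisfies $b_s>0$ and $\frac d{ds}N(g^*_s)<0$ on $[0,1]$.

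Choose null vectors $n_1,\dots,n_9$ such that, with $k_i=g^*(n_i,\cdot)$, the tensors $k_i\otimes k_i$ form a basis of the traceless tensors. After a small perturbation, no $n_i$ spans the range of $B$. Two distinct timelike planes through $n_i$ meet only in $\R n_i$, so one of them, say $V_i$, is good. On $V_i$ take $S=\pm(k_i\otimes k_i)|_{V_i}$. Then $K^2=0$, so $Q=0$, and $T_0=\pm k_i\otimes k_i$. On $V_1$ take in addition the two forms $S$ given in a $\gamma$-orthonormal basis by
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
These have $Q=\frac12$ and $Q=-\frac12$ respectively.

Complete these twenty choices to data, and rescale them, as in the first paragraph. The nonnegative combinations of the first eighteen tensors $-T_0-QP$ fill the traceless subspace, and the last two have traces of opposite signs. Hence the origin is an interior point of the convex hull of the twenty tensors. This property, admissibility, and the inequality $N(g_1)<N(g^*)$ all persist uniformly for $g$ in a small compact neighborhood of $g^*$. This proves (i) and (ii).

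If $N(g^*)<9$, we use the same forms $S$ on arbitrary timelike planes $V_i\ni n_i$, with $\dot a=\dot b=0$. We rescale them so that the paths stay in $\{N<9\}$, and conclude in the same way.
\end{proof}

\end{document}
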